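\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\M}{\mathcal{M}_{g,n}}
\newcommand{\Mb}{\overline{\mathcal{M}}_{g,n}}
\newcommand{\hP}{\widehat{P}}
\newcommand{\bP}{\mathbf{P}}
\DeclareMathOperator{\Tr}{Tr}

\title{A Verlinde formula for Liouville conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
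Liouville conformal field theory attaches to every punctured surface an infinite dimensional Hilbert space of conformal blocks, on which the mapping class group acts. We prove that this representation is square integrable and has finite von Neumann dimension. For central charge $c>37$ in every genus, and for all $c>25$ in genus zero, we compute this dimension. It equals the quantum volume of the Virasoro minimal string, an explicit intersection number on the moduli space of curves. In the same range we prove an operator version of the McShane--Mirzakhani identity, which gives an exact sum rule for Liouville correlation functions, and we show that the space of blocks is equivalent to the holomorphic quantization of Teichm\"uller space. The gap function in the identity is the logarithmic derivative of the boundary two-point function computed by Remy and Zhu.
\end{abstract}

\tableofcontents

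\section{Introduction and main results}

Liouville conformal field theory (LCFT) was introduced by Polyakov \cite{Pol} and constructed probabilistically in \cite{DKRV,GRV}. Its structure constants are now known, in the bulk by \cite{KRV} and on the boundary by \cite{Remy,RZ,ARSZ}, and the conformal bootstrap has been proved in every genus \cite{GKRV}. One motivation given by Remy and Zhu \cite{RZ} for solving the boundary theory was the study of conformal blocks and of their modular transformations. That program was pursued in \cite{GRSS1,GRSS2,GRW} and has led to the construction of a modular functor \cite{BGKRX}. Each punctured surface carries a Hilbert space of Virasoro blocks, with a projective unitary action of its mapping class group.

For a rational theory, the basic invariant of the modular functor is the dimension of the space of blocks, given by the Verlinde formula \cite{EV}. For LCFT this dimension is infinite. Physicists have proposed to count states modulo the mapping class group by applying an index theorem on the moduli space of curves \cite{Mal,Eber}. The result is a polynomial called the quantum volume, which is also the amplitude of the Virasoro minimal string of Collier, Eberhardt, M\"uhlmann and Rodriguez \cite{CEMR}. It is not an integer, so it is not a dimension in the ordinary sense. It satisfies a deformation of Mirzakhani's recursion \cite{Mir}, which \cite{CEMR} obtain from a matrix integral rather than from an identity on each surface.

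This paper shows that the quantum volume is the von Neumann dimension of the space of Liouville blocks over the mapping class group, and it supplies the identity behind the recursion. In positive genus our equalities require $c>37$. For $25<c\le 37$ we obtain finiteness of the dimension and one of the two inequalities.

\subsection{Definitions}\label{sec:def}

Fix $\gamma\in(0,2)$ and set
\begin{equation}
b=\frac{\gamma}{2},\qquad Q=b+\frac1b,\qquad c=1+6Q^2>25,\qquad \Delta(P)=\frac{Q^2}{4}+P^2 .
\end{equation}
Let $\Sigma$ be an oriented surface of genus $g$ with $n\geq1$ labelled punctures and $2g-2+n>0$. We write $d=3g-3+n$, $\cT$ for the Teichm\"uller space and $\Gamma$ for the pure mapping class group. On the Deligne--Mumford stack $\Mb$ we use the Hodge class $\lambda$, the cotangent lines $\psi_i$, the total boundary $\delta$ and the Arbarello--Cornalba classes $\kappa_k$. Integrals are taken over the stack. In particular $\Gamma=\mathrm{SL}_2(\Z)$ when $(g,n)=(1,1)$.

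The punctures carry real momenta $\bP=(P_1,\dots,P_n)$, that is, insertions $\alpha_i=Q+2iP_i$ in the notation of \cite{RZ}. All our objects are even in each $P_i$, and we take $P_i\geq0$ unless we say otherwise. Conformal blocks are sections of
\begin{equation}
\cL=\lambda^{c/2}\otimes\bigotimes_{i=1}^n\psi_i^{\Delta(P_i)} .
\end{equation}
This is a holomorphic line bundle on the contractible space $\cT$, and $\Gamma$ acts projectively on its sections.

Let $\sigma$ be a pants decomposition of $\Sigma$, seen as a set of $d$ isotopy classes of curves, and let $p\in\R_+^\sigma$. We denote by $\cF_\sigma(p)$ the Virasoro block with internal weights $\Delta(p_\alpha)$, multiplied by the positive square root of the product of DOZZ constants. The DOZZ constants are taken in their reflection symmetric normalization, without the factors that depend only on $\bP$. Up to such factors, the bootstrap formula of \cite{GKRV} reads
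\begin{equation}\label{bootstrap}
\Big\langle\prod_{i=1}^n e^{\alpha_i\phi(z_i)}\Big\rangle=\int_{\R_+^\sigma}|\cF_\sigma(p)|^2\,dp .
\end{equation}

\begin{definition}[Space of conformal blocks]
$\cH_{g,n}(\bP)$ is the Hilbert space of the sections
$J_\sigma v=\int v(p)\cF_\sigma(p)\,dp$ with $v\in L^2(\R_+^\sigma)$, normed by $\|J_\sigma v\|=\|v\|$. For a curve $\alpha\in\sigma$, the momentum operator $\hP_\alpha$ multiplies $v$ by $p_\alpha$.
\end{definition}

By the results recalled in Section \ref{sec:inputs}, neither the space nor $\hP_\alpha$ depends on $\sigma$, and $\Gamma$ acts by a projective unitary representation $\pi$. For an operator $A$ and $\varphi\in\Gamma$ we write $\varphi\cdot A=\pi(\varphi)A\pi(\varphi)^{-1}$.

\begin{definition}[Von Neumann dimension]
A projective unitary representation $\cH$ of $\Gamma$ is square integrable if there is a bounded $A\geq0$ with $\sum_{\varphi\in\Gamma}\varphi\cdot A=1$. In that case $\dim_\Gamma\cH=\Tr A$.
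\end{definition}

Equivalently, $\cH$ embeds in a multiple of the twisted regular representation, and $\dim_\Gamma\cH$ is the usual coupling constant \cite{GHJ}. See Section \ref{app:vn}.

\begin{definition}[Quantum volume \cite{CEMR}]
With $B_{2k}$ the Bernoulli numbers,
\begin{equation}\label{defV}
V_{g,n}(\bP)=\int_{\Mb}\exp\Big(\frac{c-13}{24}\kappa_1+\sum_{i=1}^nP_i^2\psi_i-\sum_{k\geq1}\frac{B_{2k}}{2k\,(2k)!}\kappa_{2k}\Big).
\end{equation}
\end{definition}

For instance $V_{0,4}=\frac{c-13}{24}+\sum_iP_i^2$ and $V_{1,1}=\frac1{24}(\frac{c-13}{24}+P_1^2)$.

\subsection{Main theorems}

Our equalities hold under the condition
\begin{equation}\label{range}
g=0\qquad\text{or}\qquad c>37\quad(\text{that is, }\gamma<\sqrt6-\sqrt2).
\end{equation}

\begin{theorem}[Verlinde formula]\label{th1}
For all $\gamma\in(0,2)$, all $(g,n)$ as above and all $\bP\in\R^n$, the representation $\cH_{g,n}(\bP)$ is square integrable, and $V_{g,n}(\bP)\leq\dim_\Gamma\cH_{g,n}(\bP)<\infty$. Under \eqref{range},
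\begin{equation}
\dim_\Gamma\cH_{g,n}(\bP)=V_{g,n}(\bP).
\end{equation}
\end{theorem}

To state the second result, let $\xi$ be the sum of two independent logistic variables, scaled so that
\begin{equation}\label{xi}
\E[e^{iu\xi}]=\frac{u^2}{4\sinh(bu/2)\sinh(u/2b)} .
\end{equation}
Define the gap functions
\begin{equation}\label{defw}
w_P(x)=\E\big[(x+\xi+P)_+-(x+\xi-P)_+\big],\qquad h_P(x)=\frac{w_P(x)}{2P}\in(0,1),
\end{equation}
with $h_0$ defined by continuity. A \emph{first pants} is an isotopy class of embedded pairs of pants in $\Sigma$ having the first puncture as one of its ends. When $(g,n)\neq(0,3)$, we attach to each first pants $Y$ the operator
\begin{equation}
G_Y=\begin{cases}
2h_{P_1}(-\hP_\alpha-\hP_\beta)&\text{if the other ends of $Y$ are curves $\alpha,\beta$,}\\[2pt]
h_{P_1}(P_j-\hP_\alpha)+h_{P_1}(-P_j-\hP_\alpha)&\text{if they are the puncture $j$ and a curve $\alpha$.}
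\end{cases}
\end{equation}
On the once-punctured torus one has $\alpha=\beta$.

\begin{theorem}[Quantum McShane--Mirzakhani identity]\label{th2}
Let $(g,n)\neq(0,3)$. For all $\gamma\in(0,2)$ the sum $\sum_YG_Y$ over all first pants converges strongly on $\cH_{g,n}(\bP)$ and is at most $1$. Under \eqref{range},
\begin{equation}\label{mcshane}
\sum_YG_Y=1 .
\end{equation}
\end{theorem}

This is a statement about correlation functions. On a given Riemann surface, the normalized integrand of \eqref{bootstrap} is a probability law for the internal momenta of the channel $\sigma$. For each $Y$, take the expectation of the corresponding gap function in any channel containing $Y$. Applied to the reproducing kernel of $\cH_{g,n}(\bP)$, \eqref{mcshane} says that these expectations add up to $1$, at every point of $\cT$.

For the third result, put smooth Hermitian metrics on $\lambda$, $\psi_i$ and $\mathcal O(\delta)$ over $\Mb$, and let $s_\delta$ be the section of $\mathcal O(\delta)$ vanishing on the boundary. Let $dv$ be the volume form on $\M$ given by a smooth metric on the log canonical bundle $K_{\log}$. It behaves like $d^2q/|q|^2$ in each plumbing coordinate $q$. For $\epsilon\geq0$ let $\cB_\epsilon$ be the space of \emph{all} holomorphic sections $f$ of $\cL$ over $\cT$ with
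\begin{equation}\label{bergman}
\int_{\cT}|f|^2\,|s_\delta|^{-Q^2/2+2\epsilon}\,dv<\infty .
\end{equation}

\begin{theorem}[Holomorphic quantization]\label{th3}
Under \eqref{range}, $\cH_{g,n}(\bP)$ and $\cB_0$ are unitarily equivalent projective representations of $\Gamma$.
\end{theorem}

\subsection{The gap function and the reflection coefficient}

Let $\overline R(\beta,\mu_1,\mu_2)$ be the boundary two-point function of \cite{RZ}, which governs the tail of one-dimensional Gaussian multiplicative chaos. By the exact formula proved there, $\overline R(Q+2iP,e^{\pi\gamma x},1)$ is a function of $P$ times
\[
\frac{e^{-2\pi iPx}}{S_b(\frac Q2+iP+ix)\,S_b(\frac Q2+iP-ix)},
\]
where $S_b$ is the double sine function. Equation \eqref{thetaw} below then gives
\begin{equation}
w_P(x)=\frac{i}{2\pi}\,\partial_x\log\overline R(Q+2iP,e^{\pi\gamma x},1).
\end{equation}
The same product of two double sine functions is the only place where $P_1$ enters the integrand of the fusion kernel. This observation is the starting point of our proof. If $b\to0$ with the lengths $\ell=4\pi bP$ fixed, the functions defining $G_Y$ converge to Mirzakhani's functions $\mathcal D/\ell_1$ and $\mathcal R/\ell_1$.

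\subsection{Discussion and perspectives}

\subsubsection{Earlier work}
That Virasoro blocks should quantize Teichm\"uller space was proposed by H.~Verlinde \cite{HV} and developed by Teschner \cite{Tes}. Theorem \ref{th3} is a form of this statement in the K\"ahler polarization. The Riemann--Roch computation leading to \eqref{defV} is due to \cite{Eber,CEMR}, and we repeat it for completeness. The model for Theorem \ref{th1} is the dimension of a discrete series of $\mathrm{SL}_2(\R)$ over a lattice \cite{Ati,GHJ}.

The classical identity is due to McShane \cite{McS} and Mirzakhani \cite{Mir}. We use her description of the gaps and her unfolding argument. Writing gaps as increments of an additive quantity goes back to Bowditch \cite{Bow}. Up to scaling, $\E(x+\xi)_+$ is the quantum logarithm of Chekhov and Fock \cite{CF}. To our knowledge the operator identity \eqref{mcshane} and the computation of $\dim_\Gamma\cH_{g,n}$ are new.

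\subsubsection{Consequences}
A square integrable representation of an infinite discrete group has no irreducible subrepresentation. Hence, for every $c>25$ and $(g,n)\neq(0,3)$, the representation on Liouville blocks is reducible and has no irreducible summand.

Suppose next that \eqref{range} holds and that the norm of $\cH_{g,n}(\bP)$ can be written as $\int_\cT|f|^2\,d\nu$ for some $\Gamma$-invariant weight $\nu$. The trace of the restriction of this form to a fundamental domain is the dimension. So the integral over $\M$ of the correlation function \eqref{bootstrap} against $\nu$ equals $V_{g,n}(\bP)$. In physics, $\nu$ is expected to be the product of the ghost and timelike Liouville partition functions \cite{CEMR}. The worldsheet formula of the Virasoro minimal string is thereby reduced to that expression for the norm, which we do not prove.

\subsubsection{What is left open}
Condition \eqref{range} is used only in a vanishing theorem. We do not know whether the equalities persist for $g\geq1$ and $25<c\leq37$. Our lower bound needs a puncture, so we do not treat $n=0$.

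\subsection{Outline of the proof}

\begin{itemize}
\item \textbf{Position operators.} We differentiate the changes of channel with respect to the external momentum $P_1$. This attaches a bounded self-adjoint operator to each arc leaving the first puncture. It plays the role of the position of the foot of the arc on a boundary of length $2P_1$.
\item \textbf{Monotonicity.} The Ponsot--Teschner formula shows that, on a four-holed sphere, these operators increase with the order of the arcs. A topological induction extends this to every surface. A telescoping sum then gives $\sum_YG_Y\leq1$.
\item \textbf{Lower bound.} Unfolding this inequality produces an operator $A$ with $\sum\varphi\cdot A\leq1$ and $\Tr A=V_{g,n}$.
\item \textbf{Upper bound.} The representation on blocks embeds in $\cB_\epsilon$. An $L^2$ index theorem shows that $\dim_\Gamma\cB_\epsilon\to V_{g,n}$ as $\epsilon\to0$. Since the two bounds agree, all the inequalities above are equalities.
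\end{itemize}

Section \ref{sec2} states the results that we import and deduces the theorems from two propositions. These are proved in Sections \ref{sec3} and \ref{sec4}. The Appendix contains the facts on von Neumann dimension and on special functions.

\section{The dimension of the space of blocks}\label{sec2}

\subsection{Known results on conformal blocks}\label{sec:inputs}

We use the modular functor of LCFT as a black box, in the form (B1)--(B4) below, together with the framing rule (B5) of Section \ref{sec:seams}. The plumbing expansion comes from \cite{GKRV}. The global statements come from the recent preprint \cite{BGKRX}, which builds on \cite{GRSS2,GRW} and on the proof of the formulas of Ponsot and Teschner \cite{PT} described in \cite{GRW}. In those works $\cL$ is described through the Weyl anomaly. We use the equivalent description by $\lambda$ and $\psi_i$, in which plumbing frames are frames over $\Mb$, as in \cite{TUY}.

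\begin{itemize}
\item[(B1)] $\cF_\sigma$ is a holomorphic section of $\cL\otimes L^2(\R_+^\sigma)$ over $\cT$. Take plumbing coordinates $(q_\alpha)_{\alpha\in\sigma}$ at the point where all curves of $\sigma$ are pinched, and a frame of $\cL$ coming from frames over $\Mb$. Then $\cF_\sigma(p)=\prod_\alpha q_\alpha^{\Delta(p_\alpha)}\mathcal G(q,p)$, where $\mathcal G(\cdot,p)$ is holomorphic on a fixed polydisc for almost every $p$.
\item[(B2)] The maps $J_\sigma$ are injective, they have the same image, and $J_{\sigma'}^{-1}J_\sigma$ is unitary. Hence $\Gamma$ acts unitarily, and $\varphi\cdot\hP_\alpha=\hP_{\varphi(\alpha)}$. The Dehn twist about $\alpha$ acts as $e^{\pm2\pi i\hP_\alpha^2}$, up to a scalar.
\item[(B3)] Suppose that $\sigma$ and $\sigma'$ share a multicurve. Then $J_{\sigma'}^{-1}J_\sigma$ is the direct integral, over the momenta of this multicurve, of the tensor product of the corresponding operators of the pieces, up to a phase in each fibre. With suitable phases these operators are strongly continuous in $\bP$.
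\item[(B4)] On the sphere with real momenta $P_1,\dots,P_4$, the passage from the channel $(12)$, with momentum $s$, to the channel $(14)$, with momentum $t$, is the Ponsot--Teschner operator $F$ of \eqref{PT} below.
\end{itemize}

To write $F$, define the real odd function $\theta$ by $S_b(\frac Q2+ix)=e^{i\theta(x)}$. Summing over all choices of signs, set
\begin{align*}
\vartheta(s)&=\tfrac12\sum\big[\theta(P_2\pm P_1\pm s)+\theta(P_4\pm P_3\pm s)\big],\\
\widetilde\vartheta(t)&=\tfrac12\sum\big[\theta(P_2\pm P_3\pm t)+\theta(P_4\pm P_1\pm t)\big],\\
m(x)&=\sum\big[\theta(x+P_2\pm P_1)+\theta(x+P_4\pm P_3)\big],\\
\Psi_s(x)&=\sqrt{4\sinh(2\pi bs)\sinh(2\pi s/b)}\;S_b(-ix+is)\,S_b(-ix-is).
\end{align*}
Then $(Fv)(t)=\int_0^\infty F(t,s)v(s)\,ds$, with
\begin{equation}\label{PT}
F(t,s)=e^{i\widetilde\vartheta(t)-i\vartheta(s)}\int_{\R+i0}\Psi_t(x+P_2+P_4)\,e^{im(x)}\,\Psi_s(x)\,dx .
\end{equation}
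This is the usual formula. The modulus of its double Gamma prefactor has been absorbed by the DOZZ constants, and its phase is $e^{i\widetilde\vartheta-i\vartheta}$. The operator $F$ is even in each $P_i$, because the blocks are. We will use this symmetry, which is not visible in \eqref{PT}.

We also use the recursion for quantum volumes, derived in \cite{CEMR} from Eynard's theorem \cite{Eyn}. In our notation $V_{0,3}=1$ and $V_{1,1}(P_1)=\int_0^\infty h_{P_1}(-2p)\,d(p^2)$. In all other cases, with $N=\{2,\dots,n\}$,
\begin{align}\label{rec}
V_{g,n}(\bP)={}&\iint_{\R_+^2}h_{P_1}(-p-p')\Big[V_{g-1,n+1}(p,p',P_N)+\sum V_{g_1,|I|+1}(p,P_I)V_{g_2,|I'|+1}(p',P_{I'})\Big]d(p^2)\,d(p'^2)\nonumber\\
&+\sum_{j\in N}\int_{\R_+}\big[h_{P_1}(P_j-p)+h_{P_1}(-P_j-p)\big]V_{g,n-1}(p,P_{N\setminus j})\,d(p^2).
\end{align}
The first sum is over $g_1+g_2=g$ and $I\sqcup I'=N$, and unstable terms are omitted.

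\subsection{Proof of the main theorems}

The theorems follow from the next two propositions.

\begin{proposition}[McShane inequality]\label{propA}
For all $\gamma\in(0,2)$, $(g,n)\neq(0,3)$ and $\bP$, every finite partial sum of $\sum_YG_Y$ is at most $1$.
\end{proposition}

\begin{proposition}[Upper bound]\label{propB}
Let $\gamma\in(0,2)$.
\begin{itemize}
\item[(a)] If $\cH_{g,n}(\bP)$ is square integrable, then it is equivalent to a subrepresentation of $\cB_\epsilon$ for every $\epsilon>0$.
\item[(b)] $\cB_\epsilon$ is square integrable and has finite dimension. Under \eqref{range}, for small $\epsilon\geq0$, this dimension is a polynomial in $\epsilon$ with constant term $V_{g,n}(\bP)$.
\end{itemize}
\end{proposition}

We first unfold Proposition \ref{propA}.

\begin{lemma}\label{unfold}
There are operators $A_{g,n}(\bP)\geq0$, measurable in $\bP$, with $\Tr A_{g,n}=V_{g,n}$, such that $T_{g,n}=\sum_\varphi\varphi\cdot A_{g,n}$ is injective and at most $1$. Moreover $T_{g,n}\leq\sum_YG_Y$ if $(g,n)\neq(0,3)$.
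\end{lemma}

\begin{proof}
Set $A_{0,3}=1$ and argue by induction on $2g-2+n$. If a first pants $Y$ has two ends that are curves, we count it twice, once for each ordering of these ends, and give each copy the weight $G'_Y=G_Y/2$. Otherwise we set $G'_Y=G_Y$. The $\Gamma$-orbits of these ordered pants correspond to the terms of \eqref{rec}. For $(g,n)=(1,1)$ there is one orbit.

Fix a representative $Y$ of each orbit. Let $r\in\{1,2\}$ be the number of distinct curves bounding it, and let $u\in\R_+^r$ be the squares of their momenta. By (B3),
\[
\cH_{g,n}(\bP)=\int^\oplus_{\R_+^r}\cH_{\Sigma\setminus Y}(u)\,du .
\]
We identify the fibres with a fixed space by choosing a pants decomposition of $\Sigma\setminus Y$. The stabilizer of the ordered pants $Y$ is an extension of the pure mapping class group $\Gamma'$ of the punctured surface $\Sigma\setminus Y$ by the group $\Z^r$ of twists about the $r$ curves. It acts fibrewise, through the representation of $\Gamma'$ up to phases. The twists act by $e^{2\pi ik\cdot u}$, $k\in\Z^r$.

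Let $A'(u)$ be the tensor product of the operators given by induction for the components of $\Sigma\setminus Y$, and let $T'(u)$ be the sum of its $\Gamma'$-translates. Let $\Pi$ be the orthogonal projection onto functions of $u$ that are constant on each unit cube of the integer lattice. By Parseval's identity, the translates of $\Pi$ by the twists add up to $1$. Set
\[
S=\int^\oplus G'_Y(u)A'(u)\,du,\qquad A_Y=S^{1/2}\,\Pi\,S^{1/2}.
\]
Then $\Tr A_Y=\int G'_Y(u)\Tr A'(u)\,du$. Summing the translates of $A_Y$ over the twists gives $S$. Summing over the whole stabilizer therefore gives $\int^\oplus G'_Y(u)T'(u)\,du$, which is injective and at most $G'_Y$.

Let $A_{g,n}$ be the sum of the $A_Y$ over the representatives. Its trace is $V_{g,n}$ by the recursion. The operator $T_{g,n}$ is injective, and $T_{g,n}\leq\sum_YG_Y\leq1$ by Proposition \ref{propA}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th1}, \ref{th2} and \ref{th3}]
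By Lemma \ref{unfold} and Lemma \ref{vn}(a), $\cH_{g,n}(\bP)$ is square integrable and has dimension at least $V_{g,n}(\bP)$. By Proposition \ref{propB}, its dimension is at most $\dim_\Gamma\cB_\epsilon<\infty$ for every $\epsilon>0$. Under \eqref{range}, letting $\epsilon\to0$ proves Theorem \ref{th1}.

The equality case of Lemma \ref{vn}(a) then gives $T_{g,n}=1$. Since $T_{g,n}\leq\sum_YG_Y\leq1$, Theorem \ref{th2} follows.

Finally, $\cH_{g,n}(\bP)$ and $\cB_0$ have the same dimension and both embed in $\cB_\epsilon$. For $\cB_0$ the embedding is the polar part of the bounded inclusion. Lemma \ref{vn}(c) gives Theorem \ref{th3}.
\end{proof}

\section{The McShane inequality}\label{sec3}

In this section we prove Proposition \ref{propA}. Each finite partial sum is strongly continuous in $\bP$ by (B3), so we may assume $P_1>0$. We write $w=w_{P_1}$ and define
\begin{equation}
E(P,p;p')=w_P(p-p')-w_P(-p-p').
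\end{equation}
This function is odd in $p$ and positive for $P,p>0$. The symmetry of $\xi$ gives $w_P(x)+w_P(-x)=2P$, and therefore
\begin{align}
E(P,p;p')&=w_P(p+p')+w_P(p-p')-2P=w_P(p'+p)-w_P(p'-p),\label{E1}\\
E(P,p;p')+E(P,p';p)&=2P-2w_P(-p-p').\label{E2}
\end{align}
Combining \eqref{E1} with \eqref{thetaw},
\begin{equation}\label{E3}
\partial_P\sum\theta(p\pm P\pm p')=2\pi E(P,p;p').
\end{equation}
Until Section \ref{sec:n1} we assume $n\geq2$.

\subsection{Seams and position operators}\label{sec:seams}

To organize the topology, fix a hyperbolic metric on $\Sigma$ in which the punctures are opened into geodesic boundaries $\partial_1,\dots,\partial_n$. This metric is auxiliary and is unrelated to $\bP$. Fix a lift of $\partial_1$ to the universal cover, and identify it with $\R$ so that one turn has length $1$.

A first pants contains two simple orthogeodesics from $\partial_1$ to its other boundary circles. A \emph{seam} is a lift of such an arc that starts on $\R$. A seam determines its first pants. It is \emph{external} if it ends on a lift of some $\partial_j$, and \emph{internal} otherwise. Its \emph{shadow} $I_e\subset\R$ is the open interval obtained by projecting orthogonally the complete geodesic on which $e$ ends.

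The seams of one first pants have disjoint shadows and end alternately on its two other boundaries. We write $e+\frac12$ for the one that follows $e$. Removing from $\R$ the shadows of the internal seams of a first pants $Y$ leaves closed intervals, called the \emph{gaps} of $Y$. We use the following fact from \cite[Section 4]{Mir}, valid for all $n\geq1$:
\begin{equation}\label{disjoint}
\text{distinct gaps, of the same or of different first pants, are disjoint.}
\end{equation}

A block has weight $\Delta(P_1)$ in a tangent vector at the first puncture, so its phase depends on a choice of argument for that vector. A seam $e$ of the first pants of $\sigma$ makes this choice: the vector points along $e$, and the lift fixes its argument. Let $J_{\sigma,e}$ be the map $J_\sigma$ with this phase. The framing rule of the modular functor is as follows, for a suitable orientation of $\R$ and up to phases independent of $P_1$.

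\begin{itemize}
\item[(B5)] If $\sigma,\sigma'$ have the same first pants, then $J_{\sigma',e}^{-1}J_{\sigma,e}$ does not depend on $P_1$. A half turn gives $J_{\sigma,e+1/2}^{-1}J_{\sigma,e}=e^{i\pi\Delta(P_1)}$. Suppose that $\sigma,\sigma'$ differ by the move in (B4). Let $f$ be a seam ending on the hole $2$, and let $f'$ be the seam ending on the curve $(14)$ with $I_f\subset I_{f'}$. Then $J_{\sigma',f'}^{-1}J_{\sigma,f}=F$.
\end{itemize}

The last assertion is the standard normalization of the fusion transformation. The four points are at $0<z<1<\infty$, and both channels use the same positive tangent vector at $0$.

For two pairs $(\sigma,e)$ and $(\sigma',e')$, let $U=J_{\sigma',e'}^{-1}J_{\sigma,e}$ and define an operator on $\cH_{g,n}(\bP)$ by
\begin{equation}\label{defX}
X_{e'}-X_e=\frac1{2\pi i}\,J_{\sigma,e}\,U^{-1}\partial_{P_1}U\,J_{\sigma,e}^{-1}.
\end{equation}
Let us check that this makes sense. Any two pants decompositions are connected by elementary moves \cite{HT}. Since $n\geq2$, those that change the first pants take place in four-holed spheres. So $U$ is a product of the operators in (B5), of phases independent of $P_1$, and of their inverses. Each factor is strongly differentiable in $P_1$ with bounded derivative; for $F$ this is shown in Lemma \ref{berry}. Thus \eqref{defX} is bounded and self-adjoint.

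By the product rule, \eqref{defX} is additive under composition. By (B5) it does not depend on $\sigma$ and $\sigma'$. It therefore defines operators $X_e$ up to a common additive term. Their differences are equivariant under Dehn twists, and
\begin{equation}\label{half}
X_{e+1/2}-X_e=P_1 .
\end{equation}
If $e$ ends on $\alpha$ and the third boundary of its pants is $\beta$, set
\begin{equation}
E_e=E(P_1,\hP_\alpha;\hP_\beta)\geq0,\qquad X_e^\pm=X_e\pm\tfrac12E_e ,
\end{equation}
with the convention $\hP_{\partial_j}=P_j$. One should think of $X_e^\pm$ as the endpoints of the shadow. By \eqref{half} and \eqref{E2},
\begin{equation}\label{gaplength}
X^-_{e+1/2}-X^+_e=w(-\hP_\alpha-\hP_\beta)\geq0 .
\end{equation}

\subsection{The four-holed sphere}

We start with the derivative of the fusion kernel. Let $P_2,P_3,P_4\geq0$. On $L^2(\R_+,ds)$ consider the operators
\[
E_2=E(P_1,P_2;s),\qquad E_4=F^{-1}E(P_1,P_4;t)F,\qquad E_s=E(P_1,s;P_2),
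\]
and for $\tau\in\R$ write $M^{(\tau)}=e^{-2\pi i\tau s^2}Me^{2\pi i\tau s^2}$.

\begin{lemma}\label{berry}
The operator $D=\frac1{2\pi i}F^{-1}\partial_{P_1}F$ exists, is bounded, and has the following properties.
\begin{itemize}
\item[(a)] $P_1\pm D\geq\frac12(E_2+E_4)$.
\item[(b)] $(D-\frac12E_4)^{(\tau)}\to\pm\frac12E_s$ weakly as $\tau\to\pm\infty$.
\item[(c)] $\int_\R E_4^{(\tau)}\,d\tau=E_s\,E(s,P_4;P_3)/(2s)$.
\end{itemize}
\end{lemma}

\begin{proof}
The functions $\Psi_s$ are the eigenfunctions of $e^{ib\partial_x}+2\cosh(2\pi bx)$. By Kashaev's theorem \cite{Kas,TF}, $(\Psi v)(x)=\int_0^\infty\Psi_s(x+i0)v(s)\,ds$ defines a unitary map from $L^2(\R_+)$ onto $L^2(\R)$. Since $\overline{\Psi_t(y+i0)}=\Psi_t(-y+i0)$, formula \eqref{PT} says that
\[
F=e^{i\widetilde\vartheta}\,\Psi^*\,\mathcal R\,e^{im}\,\Psi\,e^{-i\vartheta},
\]
where $\mathcal R$ is the reflection $x\mapsto-x-P_2-P_4$. Only the three phases depend on $P_1$. By \eqref{thetaw} and \eqref{E3}, their derivatives are the bounded functions
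\[
\partial_{P_1}m=2\pi\big(w(x+P_2)-P_1\big),\qquad\partial_{P_1}\vartheta=\pi E(P_1,P_2;s),\qquad\partial_{P_1}\widetilde\vartheta=\pi E(P_1,P_4;t).
\]
Hence $D$ exists, and
\begin{equation}\label{Dformula}
D=W(P_2,P_4)-P_1-\tfrac12E_2+\tfrac12E_4,\qquad W(P_2,P_4)=e^{i\vartheta}Ke^{-i\vartheta},\qquad K=\Psi^*w(x+P_2)\Psi .
\end{equation}
This computation is valid for either sign of $P_2$ and of $P_4$, and always $0\leq W\leq2P_1$. Now $D$ is even in $P_2$ and $P_4$, whereas $E_2$ is odd in $P_2$ and $E_4$ is odd in $P_4$. Therefore
\begin{gather}
P_1+D=W(-P_2,P_4)+\tfrac12(E_2+E_4),\qquad P_1-D=2P_1-W(P_2,-P_4)+\tfrac12(E_2+E_4),\nonumber\\
E_4=W(P_2,-P_4)-W(P_2,P_4).\label{E4W}
\end{gather}
The first line proves (a).

By Lemma \ref{kernel}, on compact subsets of $(0,\infty)$ we have
\begin{equation}\label{Kloc}
K=w(P_2+s)\,\Pi_++w(P_2-s)\,\Pi_-+\text{an operator with smooth kernel},
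\end{equation}
where $\Pi_\pm$ project onto positive and negative frequencies. Let $v\in C_c^\infty(0,\infty)$ and $v_\tau=e^{2\pi i\tau s^2-i\vartheta}v$. As $\tau\to\pm\infty$, $v_\tau$ tends weakly to $0$, and $\|\Pi_\mp v_\tau\|\to0$ by non-stationary phase. So $W(P_2,P_4)^{(\tau)}\to w(P_2\pm s)$ weakly. By \eqref{E1},
\[
w(P_2\pm s)-P_1-\tfrac12E_2=\pm\tfrac12\big(w(P_2+s)-w(P_2-s)\big)=\pm\tfrac12E_s .
\]
Together with \eqref{Dformula}, this proves (b).

For (c), let $\vartheta_\pm$ be the function $\vartheta$ computed with $\pm P_4$. By \eqref{E4W}, the kernel of $E_4$ is
\[
K(s,s')\Big(e^{i\vartheta_-(s)-i\vartheta_-(s')}-e^{i\vartheta_+(s)-i\vartheta_+(s')}\Big).
\]
The kernel of $\Pi_\pm$ is $\pm\frac{i}{2\pi}(s-s'\pm i0)^{-1}$, and the bracket vanishes on the diagonal. By \eqref{Kloc} the kernel of $E_4$ is therefore smooth, and by \eqref{E3} its diagonal is
\[
E_4(s,s)=\frac{E_s}{2\pi}\,\partial_s(\vartheta_+-\vartheta_-)=\frac{E_s}{2\pi}\,\partial_s\sum\theta(P_4\pm s\pm P_3)=E_s\,E(s,P_4;P_3).
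\]
For $v\in C_c^\infty(0,\infty)$, Fourier inversion gives $\int_\R\langle v,E_4^{(\tau)}v\rangle\,d\tau=\int E_4(s,s)|v(s)|^2\frac{ds}{2s}$. The left side is a closed nonnegative form and the right side is a bounded form, so (c) follows.
\end{proof}

Now let $Z\subset\Sigma$ be a four-holed sphere with geodesic boundary that contains $\partial_1$. Two of its boundary circles may be the same curve of $\Sigma$. By (B3), Lemma \ref{berry} applies in each fibre over the momenta of $\partial Z$.

A \emph{$Z$-seam} is a seam whose arc lies in $Z$ and ends on $\partial Z$. The shadows of the $Z$-seams are disjoint, so the $Z$-seams are ordered. Call two of them adjacent if they are less than one turn apart, their arcs are disjoint, and they end on different boundary circles of $Z$. Modulo full turns, the $Z$-seams are the slopes $\mathbb Q\cup\{\infty\}$ with their cyclic order, and adjacency is that of the Farey graph. In particular any two $Z$-seams $a<a'$ are joined by an increasing chain of adjacent ones.

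\begin{lemma}\label{four}
Let $e$ be a seam whose arc lies in $Z$ and ends on an interior curve $\alpha$ of $Z$. Label the holes so that $\alpha$ separates $1,2$ from $3,4$. Let $(a_k)_{k\in\Z}$ be the $Z$-seams with shadow in $I_e$ that cross $\alpha$ once, in increasing order.
\begin{itemize}
\item[(a)] If $a<a'$ are $Z$-seams, then $X_a^+\leq X_{a'}^-$.
\item[(b)] If $a$ is a $Z$-seam with $I_a\subset I_e$, then $X_e^-\leq X_a^-\leq X_a^+\leq X_e^+$.
\item[(c)] The sum $M=\sum_k(X^-_{a_{k+1}}-X^+_{a_k})$ converges strongly, and with $s=\hP_\alpha$,
\[
\int_0^1M^{(\tau)}\,d\tau=2h_s(-P_3-P_4)\,E_e .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider two adjacent $Z$-seams, and for the moment label the holes so that they end on $2$ and $4$. Call the first one $f$. In the notation of (B5) the second one is $f'\pm\frac12$, so
\begin{equation}\label{adj}
X_{f'\pm1/2}-X_f=D\pm P_1 .
\end{equation}
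Lemma \ref{berry}(a) is exactly statement (a) for these pairs. The general case of (a) follows along an increasing chain.

The seam $a_0$ is adjacent to $f=e-\frac12$, and we may assume that it ends on the hole $4$. By \eqref{adj} and \eqref{half}, $X_{a_0}^--X_e=D-\frac12E_4$. The Dehn twist about $\alpha$ fixes $e$ and sends $a_k$ to $a_{k\pm2}$. The sequence $X^-_{a_{2k}}$ is increasing by (a), and by Lemma \ref{berry}(b) its two limits are $X_e^-$ and $X_e^+$. Every $Z$-seam with shadow in $I_e$ lies between $a_{-2k}$ and $a_{2k}$ for large $k$. This proves (b).

By telescoping, $M=E_e-\sum_kE_{a_k}$. The terms with $k$ even are the operators $E_4^{(j)}$, $j\in\Z$. By Lemma \ref{berry}(c), the average of their sum over $\tau\in[0,1]$ is $E_e\,E(s,P_4;P_3)/(2s)$. The terms with $k$ odd give the same expression with $3$ and $4$ exchanged. Now (c) follows from \eqref{E2}.
\end{proof}

\subsection{Surfaces with at least two punctures}

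We extend the monotonicity from four-holed spheres to $\Sigma$, using external seams as reference points.

\begin{lemma}\label{trap}
If $a$ is an external seam whose foot lies in $I_e$, then $X_e^-\leq X_a\leq X_e^+$.
\end{lemma}

\begin{proof}
If $e$ is external then $a=e$. Suppose that $e$ ends on a curve $\alpha$, and choose a pants decomposition $\sigma$ containing the pants of $e$. We argue by induction on
\[
N(\sigma,\alpha)=\sum_{\beta\in\sigma\setminus\{\alpha\}}i(a,\beta),
\]
where $i$ is the geometric intersection number in $\Sigma$.

Erasing $\alpha$ from $\sigma$ produces a four-holed sphere $Z$. Let $a_*$ be the initial segment of $a$, up to its first return to $\partial Z$. It is a simple arc, and it ends on a boundary circle $\beta\neq\partial_1$. So it is homotopic to a $Z$-seam $e'$, and the foot of $a$ lies in $I_{e'}$. The shadow of a $Z$-seam is either contained in $I_e$ or disjoint from it, hence $I_{e'}\subset I_e$. By Lemma \ref{four}(b), it suffices to prove the claim for $e'$.

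If $e'$ is external we are done. Otherwise $\beta\in\sigma\setminus\{\alpha\}$. Let $\alpha'$ be the third boundary of the pants of $e'$, and let $\sigma'$ be $\sigma$ with $\alpha$ replaced by $\alpha'$. The curve $\alpha'$ is isotopic to the frontier of a thin neighbourhood of $\partial_1\cup a_*\cup\beta$ in $Z$. The arc $a$ is simple and does not return to $\partial_1$. So it crosses this frontier once near each point of $a\cap\beta$ other than the endpoint of $a_*$, and nowhere else. Thus $i(a,\alpha')\leq i(a,\beta)-1$, and
\[
N(\sigma',\beta)=N(\sigma,\alpha)-i(a,\beta)+i(a,\alpha')<N(\sigma,\alpha).\qedhere
\]
\end{proof}

\begin{lemma}\label{dense}
If $e$ is internal, then $I_e$ contains feet of external seams arbitrarily close to each of its endpoints.
\end{lemma}

\begin{proof}
The shadows of the seams $a_k$ of Lemma \ref{four} converge to the two endpoints of $I_e$. It is therefore enough to show that every shadow contains the foot of an external seam.

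Choose $\sigma$ containing the pants of $e$, and erase the first leg from its dual graph. We obtain a connected trivalent graph with $n-1\geq1$ legs, and $e$ determines an oriented edge of it. Replacing $e$ by $a_0$ or by $a_1$ shrinks the shadow, keeps the graph, and realizes either of the two possible steps of a non-backtracking walk. The seam becomes external when the walk leaves through a leg.

Such a walk can always reach a leg. This is clear if a leg can be reached from the next vertex without using the current edge. If not, the current edge is a bridge and the part of the graph ahead has no leg. That part contains a cycle, around which the walk can turn in order to cross the bridge in the other direction.
\end{proof}

\begin{lemma}\label{order}
If $e,e'$ are internal seams with $\inf I_e<\sup I_{e'}$, then $X_e^-\leq X_{e'}^+$.
\end{lemma}

\begin{proof}
We first show that $X_a\leq X_{a'}$ for external seams $a<a'$. If they differ by full turns, this is \eqref{half}. Otherwise the simple arc $a'$ leaves the pants of $a$ through its interior boundary. Its foot then lies in the shadow of $a+k+\frac12$ for some integer $k\geq0$. By Lemma \ref{trap} and \eqref{gaplength}, $X_{a'}\geq X^-_{a+k+1/2}\geq X_a$.

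By Lemma \ref{dense} we can choose external seams $a<a'$ with feet in $I_e$ and $I_{e'}$ respectively. Then Lemma \ref{trap} gives $X_e^-\leq X_a\leq X_{a'}\leq X_{e'}^+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propA} for $n\geq2$]
Every gap has the form $[\sup I_e,\inf I_{e'}]$ with $e,e'$ internal. We attach to it the operator $X^-_{e'}-X^+_e$. By \eqref{gaplength} and the definition of $E$, the operators attached to the gaps of $Y$ in one period add up to $2P_1G_Y$.

Take finitely many first pants, and list their gaps in one period in increasing order as $[\sup I_{e_i},\inf I_{e_i'}]$, $1\leq i\leq r$. Set $e_{r+1}=e_1+1$. By \eqref{disjoint} and Lemma \ref{order}, $X^-_{e_i'}\leq X^+_{e_{i+1}}$. Hence
\[
2P_1\sum_YG_Y=\sum_{i=1}^r(X^-_{e_i'}-X^+_{e_i})\leq X^+_{e_{r+1}}-X^+_{e_1}=2P_1 .\qedhere
\]
\end{proof}

\subsection{Surfaces with one puncture}\label{sec:n1}

When $n=1$ there are no external seams. We get around this by gluing on a pair of pants.

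\begin{proof}[Proof of Proposition \ref{propA} for $n=1$]
Let $\Sigma$ have type $(g,2)$, with $P_1>0$. Let $\alpha$ be a curve that separates the two punctures from a subsurface $\Sigma'$ of type $(g,1)$, and let $e$ be a seam ending on $\alpha$. With $s=\hP_\alpha$, (B3) gives
\[
\cH_{g,2}(P_1,P_2)=\int^\oplus_{\R_+}\cH_{g,1}(s)\,ds .
\]
Each first pants $Y$ of $\Sigma'$, glued to the pants of $e$, forms a four-holed sphere. Let $a_k^Y$ and $M_Y$ be the associated seams and operator from Lemma \ref{four}. All the $a^Y_k$ are internal.

Let $\tilde\alpha$ be the geodesic on which $e$ ends. The ideal points behind $\tilde\alpha$ project bijectively both onto $\tilde\alpha$ and onto $I_e$. The resulting homeomorphism $\tilde\alpha\to I_e$ sends the gaps of $Y$ in $\Sigma'$ to the intervals $[\sup I_{a^Y_k},\inf I_{a^Y_{k+1}}]$. By \eqref{disjoint} for $\Sigma'$, these intervals are pairwise disjoint as $Y$ and $k$ vary. Applying Lemma \ref{order} and telescoping between the two endpoints of $I_e$, we get, for any finite family of pants $Y$,
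\[
\sum_YM_Y\leq X_e^+-X_e^-=E(P_1,s;P_2).
\]
Conjugate this inequality by $e^{2\pi i\tau s^2}$ and average over $\tau\in[0,1]$. By Lemma \ref{four}(c), the result is
\[
E(P_1,s;P_2)\sum_YG_Y\leq E(P_1,s;P_2),
\]
where $G_Y$ acts in the fibre $\cH_{g,1}(s)$. Since $E(P_1,s;P_2)>0$ for $s>0$, we obtain $\sum_YG_Y\leq1$ for almost every $s$. By strong continuity this holds for all $s\geq0$.
\end{proof}

\section{The upper bound}\label{sec4}

In this section we prove Proposition \ref{propB}.

\subsection{Embedding the blocks}

\begin{lemma}\label{growth}
There is a constant $C$ such that $\|\cF_\sigma\|^2\leq C|s_\delta|^{Q^2/2}$ on $\cT$.
\end{lemma}

\begin{proof}
By (B2), the left side is independent of $\sigma$ and descends to $\M$. So we may work locally on the compact space $\Mb$.

Let $\mathcal D_\sigma$ be obtained from $\cT$ by dividing by the twists about the curves of $\sigma$ and then allowing these curves to be pinched. It is a complex manifold, \'etale over $\Mb$. Its boundary is a normal crossing union of connected smooth divisors, one for each curve of $\sigma$. The images of the $\mathcal D_\sigma$ cover $\Mb$. See \cite{HK}.

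Take a chart $(q_1,\dots,q_r,z)$ of $\mathcal D_\sigma$ in which the boundary is $q_1\cdots q_r=0$, and a frame of $\cL$ coming from $\Mb$. Restrict $p$ to a bounded set, and consider the $L^2$-valued holomorphic function
\[
\mathcal G=\prod_{k=1}^rq_k^{-\Delta(p_k)}\cF_\sigma .
\]
Changing the chart or the frame multiplies $\mathcal G$ by an invertible holomorphic factor. By (B1), $\mathcal G$ is single valued and extends holomorphically near the point where all curves are pinched. Its monodromy around a boundary divisor is locally constant, and its Laurent coefficients are holomorphic along that divisor. Since each divisor is connected, $\mathcal G$ extends across the smooth part of the boundary in every chart, and then everywhere by Hartogs' theorem.

Rescale the chart so that it contains the closed unit polydisc. On the torus $|q_1|=\dots=|q_r|=1$ we have $\|\mathcal G\|\leq\|\cF_\sigma\|$. By the maximum principle, $\|\mathcal G\|$ is bounded on the polydisc, uniformly in the cutoff on $p$. The lemma follows because $\Delta(p_k)\geq Q^2/4$.
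\end{proof}

\begin{proof}[Proof of Proposition \ref{propB}(a)]
Restrict the integral \eqref{bergman} to a fundamental domain of $\Gamma$. Evaluation at a point has norm $\|\cF_\sigma\|$ on $\cH_{g,n}(\bP)$, so this quadratic form is given by an operator $A\geq0$ with
\[
\Tr A\leq C\int_{\M}|s_\delta|^{2\epsilon}\,dv<\infty
\]
by Lemma \ref{growth}. The full integral \eqref{bergman} is a constant multiple of $\sum_\varphi\langle f,(\varphi\cdot A)f\rangle$. By Lemma \ref{vn}(b) it is finite on a dense subspace. So $f\mapsto f$ is a densely defined injective intertwiner from $\cH_{g,n}(\bP)$ to $\cB_\epsilon$. It is closed, because convergence in either space implies pointwise convergence. Its polar part is an isometric intertwiner.
\end{proof}

\subsection{The index computation}

On $\Mb$ consider the real line bundle
\[
L=\frac c2\lambda+\sum_i\Delta(P_i)\psi_i-\frac{Q^2}4\delta .
\]
Using $\kappa_1=12\lambda-\delta+\sum\psi_i$ and $K_{\log}=\kappa_1+\lambda$, we find
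\begin{equation}\label{classes}
L-K_{\log}=\frac{c-25}{24}\kappa_1-\frac\lambda2+\sum_iP_i^2\psi_i,\qquad L-\frac12K_{\log}=\frac{c-13}{24}\kappa_1+\sum_iP_i^2\psi_i .
\end{equation}
The class $\kappa_1+a\lambda$ is ample for $a>-1$, and the $\psi_i$ are nef; see \cite{Cor} and \cite[Chapter XIV]{ACG}. In genus zero $\lambda=0$. Therefore, under \eqref{range}, the class $N_\epsilon=L+\epsilon\delta-K_{\log}$ is ample for small $\epsilon\geq0$.

\begin{proof}[Proof of Proposition \ref{propB}(b)]
Write $\cL=K_\cT\otimes\cN$, and give $\cN$ the $\Gamma$-invariant metric induced by a smooth metric on $N_\epsilon$. When $N_\epsilon$ is ample, we choose this metric with positive curvature. Up to an equivalent invariant norm, $\cB_\epsilon$ is the space of square integrable holomorphic $\cN$-valued $(d,0)$-forms on $\cT$.

\medskip\noindent\textbf{Step 1: a metric of bounded geometry.}
We use a standard K\"ahler metric of Poincar\'e type on $\M$,
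\[
\omega=\omega_0+\eta\,i\partial\bar\partial u .
\]
Here $\omega_0$ is a K\"ahler form on the orbifold $\Mb$ and $\eta>0$ is small. In each boundary chart $u=-\sum_k\log y_k$ up to a smooth function, where $y_k=-\log|q_k|^2$ up to a smooth function.

This metric is complete and has finite volume. In the coordinates $(\log q_k,z)$ it is comparable to a product of hyperbolic half-planes and a Euclidean ball, with bounded covariant derivatives of all orders \cite{Kob}. Twists about disjoint curves generate a free abelian subgroup of $\Gamma$, so the universal covers of the punctured charts embed in $\cT$. Hence $(\cT,\omega)$ and $\cN$ have bounded geometry. In particular the reproducing kernel of $\cB_\epsilon$ is bounded on the diagonal. Compressing the indicator of a fundamental domain to $\cB_\epsilon$ shows that $\cB_\epsilon$ is square integrable and that its dimension is the integral of this diagonal over $\M$. This is finite.

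\medskip\noindent\textbf{Step 2: the $L^2$ index.}
We follow \cite{Ati,CG}. Let $\Box_j$ be the Dolbeault Laplacian on $\cN$-valued $(d,j)$-forms on $\cT$, and let
\[
k_\tau(x)=\sum_j(-1)^j\operatorname{tr}e^{-\tau\Box_j}(x,x).
\]
Projective phases cancel on the diagonal, so $k_\tau$ descends to $\M$. By bounded geometry, the heat kernels and their derivatives are bounded in $x$, locally uniformly in $\tau>0$. By the local McKean--Singer identity, $\partial_\tau k_\tau$ is the divergence of a bounded invariant vector field. Since $\M$ is complete and has finite volume, $\int_{\M}k_\tau$ is independent of $\tau$.

As $\tau\to0$, $k_\tau$ converges uniformly to the Riemann--Roch density. As $\tau\to\infty$, each trace decreases to the diagonal of the projection onto harmonic forms. Assume now that $N_\epsilon$ is ample. The Bochner--Kodaira--Nakano inequality on the complete K\"ahler manifold $\cT$ excludes nonzero $L^2$ harmonic $(d,j)$-forms with $j\geq1$. We conclude that
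\begin{equation}\label{index}
\dim_\Gamma\cB_\epsilon=\int_{\M}\operatorname{td}(\omega)\operatorname{ch}(K_\cT\otimes\cN).
\end{equation}

\medskip\noindent\textbf{Step 3: Chern--Weil forms.}
Let $T_{\log}$ be the logarithmic tangent bundle of $\Mb$, and use the smooth local frame dual to $(\partial y_k,dz)$. In this frame the matrix of $\omega$ is the sum of two terms. The first is block diagonal, with one block $\operatorname{diag}(\eta y_k^{-2})$ and one positive definite block that is smooth in $q$, $z$ and the $1/y_k$. In the second, every nonzero entry lies in a row or column indexed by some $k\le r$ and carries the corresponding factor $q_k$ or $\bar q_k$.

It follows that the connection and curvature matrices in this frame are bounded with respect to $\omega$. So the metric on $T_{\log}$ is good in the sense of Mumford, and its Chern forms represent the Chern classes of $T_{\log}$ \cite[Theorem 1.4]{Mum}. Writing $\operatorname{td}=e^{c_1/2}\widehat A$, equation \eqref{index} becomes
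\begin{equation}\label{index2}
\dim_\Gamma\cB_\epsilon=\int_{\Mb}e^{L+\epsilon\delta-\frac12K_{\log}}\,\widehat A(T_{\log}).
\end{equation}

\medskip\noindent\textbf{Step 4: Riemann--Roch.}
The dual of $T_{\log}$ is the direct image, from the universal curve, of the square of the relative dualizing sheaf twisted by the marked points. By Chiodo's formula \cite{Chi}, its Chern character in degree $2k\geq2$ is $\frac{B_{2k+1}(2)}{(2k+1)!}\kappa_{2k}$ plus terms proportional to $B_{2k+1}(1)$ or $B_{2k+1}(0)$. These two values of the Bernoulli polynomial vanish, and $B_{2k+1}(2)=2k+1$. So the sum of the $2k$-th powers of the Chern roots of $T_{\log}$ is $\kappa_{2k}$, and
\[
\widehat A(T_{\log})=\exp\Big(-\sum_{k\geq1}\frac{B_{2k}}{2k\,(2k)!}\kappa_{2k}\Big).
\]
By \eqref{classes}, the right side of \eqref{index2} is a polynomial in $\epsilon$ whose value at $0$ is \eqref{defV}.
\end{proof}

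\section{Appendix}

\subsection{Useful facts on von Neumann dimension}\label{app:vn}

All representations below are projective unitary representations of $\Gamma$ with the same multiplier.

\begin{lemma}\label{vn}
\begin{itemize}
\item[(a)] Suppose that $A\geq0$ and that $T=\sum\varphi\cdot A$ is injective and at most $1$. Then $\cH$ is square integrable and $\dim_\Gamma\cH\geq\Tr A$. If the two sides are equal and finite, then $T=1$.
\item[(b)] If $\cH$ is square integrable and $A\geq0$ has finite trace, then $\sum_\varphi\langle v,(\varphi\cdot A)v\rangle<\infty$ on a dense subspace.
\item[(c)] Suppose that $\cH_1$ and $\cH_2$ have the same finite dimension $V$, and that for each $\epsilon>0$ both embed in a representation $\mathcal K_\epsilon$ with $\dim_\Gamma\mathcal K_\epsilon\to V$. Then $\cH_1$ and $\cH_2$ are equivalent.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The map $v\mapsto(A^{1/2}\pi(\varphi)^{-1}v)_\varphi$ is a bounded injective intertwiner into a multiple of the twisted regular representation. Its polar part is an isometric intertwiner. Pulling back the projection onto the component $\varphi=1$ gives $A_0\geq0$ with $\sum\varphi\cdot A_0=1$. For any $A\geq0$,
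\begin{equation}\label{swap}
\Tr A=\sum_\varphi\Tr\big(A^{1/2}(\varphi^{-1}\cdot A_0)A^{1/2}\big)=\sum_\varphi\Tr\big(A_0^{1/2}(\varphi\cdot A)A_0^{1/2}\big).
\end{equation}
So $\Tr A=\Tr(A_0^{1/2}TA_0^{1/2})\leq\Tr A_0$, which also shows that the dimension is well defined. In the case of finite equality, $1-T$ vanishes on the range of $A_0^{1/2}$. It commutes with $\Gamma$, and the translates of this range span a dense subspace. Hence $T=1$.

(b) By \eqref{swap}, the sum is finite for the image under $A_0^{1/2}$ of any vector. It is then finite for the translates of these vectors and for their linear combinations.

(c) By the comparison theorem, there is a central projection $z$ of the twisted group von Neumann algebra such that $z\cH_1$ embeds in $z\cH_2$ and $(1-z)\cH_2$ embeds in $(1-z)\cH_1$. Both $\dim z\cH_1$ and $\dim z\cH_2$ are within $\dim\mathcal K_\epsilon-V$ of $\dim z\mathcal K_\epsilon$, so they are equal. The same holds for $1-z$. Both embeddings are therefore onto.
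\end{proof}

\subsection{Special functions}

For $0<\operatorname{Re}z<Q$ the double sine function, denoted $S_{\gamma/2}$ in \cite{RZ}, is given by
\[
\log S_b(z)=\int_0^\infty\frac{du}{u}\left[\frac{\sinh((\frac Q2-z)u)}{2\sinh(bu/2)\sinh(u/2b)}-\frac{Q-2z}{u}\right].
\]
Take $z=\frac Q2+ix$ and differentiate in $x$. With \eqref{xi} this gives
\[
\theta'(x)=2\,\E\int_0^\infty\frac{1-\cos((x+\xi)u)}{u^2}\,du=\pi\,\E|x+\xi| ,
\]
and hence
\begin{equation}\label{thetaw}
\theta'(x+P)-\theta'(x-P)=2\pi\big(w_P(x)-P\big).
\end{equation}

We also use three standard properties of the meromorphic continuation of $S_b$. Its only pole on the imaginary axis is at $0$, where $S_b(z)\sim1/(2\pi z)$. For real $s\neq0$ one has $|S_b(2is)|^{-2}=4\sinh(2\pi bs)\sinh(2\pi s/b)$. Finally, as $\operatorname{Im}z\to\pm\infty$ in vertical strips, $S_b(z)$ is asymptotic to a constant times $e^{\mp\frac{i\pi}2z(z-Q)}$.

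\begin{lemma}\label{kernel}
Let $f$ be smooth and bounded on $\R$, and let $\Pi_\pm$ be the orthogonal projections of $L^2(\R)$ with kernels $\pm\frac i{2\pi}(s-s'\pm i0)^{-1}$. Then the kernel of
\[
\Psi^*f\Psi-f(s)\Pi_+-f(-s)\Pi_-
\]
is smooth on $(0,\infty)^2$.
\end{lemma}

\begin{proof}
Fix a compact interval $I\subset(0,\infty)$ and a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $I$. For $s\in I$, the real singularities of $\Psi_s$ are simple poles at $x=\pm s$. By the properties above, the residues are $\frac i{2\pi}u_\pm(s)$, with $u_\pm$ smooth and of modulus $1$. Moreover $\Psi_s(x)$ decays exponentially as $|x|\to\infty$, and so do its derivatives in $s$, by Cauchy's formula. Subtracting the two poles, we get for $v$ supported in $I$
\[
(\Psi v)(x)=(\chi u_+\Pi_+v)(x)+(\chi u_-\Pi_-v)(-x)+\int_I\rho(x,s)v(s)\,ds .
\]
Here $\rho$ is smooth, and it decays exponentially in $x$ together with its derivatives in $s$.

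The first two terms have disjoint supports, and every term of $\Psi^*f\Psi$ involving $\rho$ has a smooth kernel. Hence, up to a smooth kernel on $I\times I$,
\[
\Psi^*f\Psi=\Pi_+\chi^2f(s)\,\Pi_++\Pi_-\chi^2f(-s)\,\Pi_- .
\]
The commutator of $\Pi_\pm$ with a function in $C_c^\infty(\R)$ has a smooth kernel with all derivatives in $L^2(\R^2)$. Since $\Pi_\pm^2=\Pi_\pm$ and $\chi=1$ on $I$, the lemma follows.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{ARSZ} M.~Ang, G.~Remy, X.~Sun, T.~Zhu, Derivation of all structure constants for boundary Liouville CFT, arXiv:2305.18266.

\bibitem{ACG} E.~Arbarello, M.~Cornalba, P.~Griffiths, \emph{Geometry of Algebraic Curves II}, Springer, 2011.

\bibitem{Ati} M.~Atiyah, Elliptic operators, discrete groups and von Neumann algebras, \emph{Ast\'erisque} 32--33 (1976).

\bibitem{BGKRX} G.~Baverez, C.~Guillarmou, A.~Kupiainen, R.~Rhodes, Y.~Xie, Virasoro conformal blocks and modular functor from Liouville CFT, arXiv:2610.03540.

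\bibitem{Bow} B.~Bowditch, A proof of McShane's identity via Markoff triples, \emph{Bull. London Math. Soc.} 28 (1996).

\bibitem{CG} J.~Cheeger, M.~Gromov, On the characteristic numbers of complete manifolds of bounded curvature and finite volume, in \emph{Differential Geometry and Complex Analysis}, Springer, 1985.

\bibitem{CF} L.~Chekhov, V.~Fock, A quantum Teichm\"uller space, \emph{Theoret. Math. Phys.} 120 (1999).

\bibitem{Chi} A.~Chiodo, Towards an enumerative geometry of the moduli space of twisted curves and $r$th roots, \emph{Compos. Math.} 144 (2008).

\bibitem{CEMR} S.~Collier, L.~Eberhardt, B.~M\"uhlmann, V.~Rodriguez, The Virasoro minimal string, \emph{SciPost Phys.} 16 (2024).

\bibitem{Cor} M.~Cornalba, On the projectivity of the moduli spaces of curves, \emph{J. Reine Angew. Math.} 443 (1993).

\bibitem{DKRV} F.~David, A.~Kupiainen, R.~Rhodes, V.~Vargas, Liouville quantum gravity on the Riemann sphere, \emph{Comm. Math. Phys.} 342 (2016).

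\bibitem{Eber} L.~Eberhardt, Off-shell partition functions in 3d gravity, arXiv:2204.09789.

\bibitem{Eyn} B.~Eynard, Recursion between Mumford volumes of moduli spaces, \emph{Ann. Henri Poincar\'e} 12 (2011).

\bibitem{GRSS1} P.~Ghosal, G.~Remy, X.~Sun, Y.~Sun, Probabilistic conformal blocks for Liouville CFT on the torus, \emph{Duke Math. J.} 173 (2024).

\bibitem{GRSS2} P.~Ghosal, G.~Remy, X.~Sun, Y.~Sun, Analyticity and symmetry of Virasoro conformal blocks via Liouville CFT, preprint.

\bibitem{GHJ} F.~Goodman, P.~de la Harpe, V.~Jones, \emph{Coxeter Graphs and Towers of Algebras}, Springer, 1989.

\bibitem{GKRV} C.~Guillarmou, A.~Kupiainen, R.~Rhodes, V.~Vargas, Segal's axioms and bootstrap for Liouville theory, arXiv:2112.14859.

\bibitem{GRV} C.~Guillarmou, R.~Rhodes, V.~Vargas, Polyakov's formulation of 2d bosonic string theory, \emph{Publ. Math. IH\'ES} 130 (2019).

\bibitem{GRW} C.~Guillarmou, R.~Rhodes, B.~Wu, Conformal bootstrap for surfaces with boundary in Liouville CFT. Part II: spectral resolution and bootstrap, arXiv:2610.03539.

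\bibitem{HT} A.~Hatcher, W.~Thurston, A presentation for the mapping class group of a closed orientable surface, \emph{Topology} 19 (1980).

\bibitem{HK} J.~Hubbard, S.~Koch, An analytic construction of the Deligne--Mumford compactification of the moduli space of curves, \emph{J. Differential Geom.} 98 (2014).

\bibitem{Kas} R.~Kashaev, On the spectrum of Dehn twists in quantum Teichm\"uller theory, in \emph{Physics and Combinatorics 2000}, World Scientific, 2001.

\bibitem{Kob} R.~Kobayashi, K\"ahler--Einstein metric on an open algebraic manifold, \emph{Osaka J. Math.} 21 (1984).

\bibitem{KRV} A.~Kupiainen, R.~Rhodes, V.~Vargas, Integrability of Liouville theory: proof of the DOZZ formula, \emph{Ann. of Math.} 191 (2020).

\bibitem{Mal} A.~Maloney, Geometric microstates for the three dimensional black hole?, arXiv:1508.04079.

\bibitem{McS} G.~McShane, Simple geodesics and a series constant over Teichm\"uller space, \emph{Invent. Math.} 132 (1998).

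\bibitem{Mir} M.~Mirzakhani, Simple geodesics and Weil--Petersson volumes of moduli spaces of bordered Riemann surfaces, \emph{Invent. Math.} 167 (2007).

\bibitem{Mum} D.~Mumford, Hirzebruch's proportionality theorem in the non-compact case, \emph{Invent. Math.} 42 (1977).

\bibitem{Pol} A.~Polyakov, Quantum geometry of bosonic strings, \emph{Phys. Lett. B} 103 (1981).

\bibitem{PT} B.~Ponsot, J.~Teschner, Liouville bootstrap via harmonic analysis on a noncompact quantum group, arXiv:hep-th/9911110.

\bibitem{Remy} G.~Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory, \emph{Duke Math. J.} 169 (2020).

\bibitem{RZ} G.~Remy, T.~Zhu, Integrability of boundary Liouville conformal field theory, \emph{Comm. Math. Phys.} 395 (2022), arXiv:2002.05625.

\bibitem{TF} L.~Takhtajan, L.~Faddeev, The spectral theory of a functional-difference operator in conformal field theory, \emph{Izv. Math.} 79 (2015).

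\bibitem{Tes} J.~Teschner, An analog of a modular functor from quantized Teichm\"uller theory, in \emph{Handbook of Teichm\"uller Theory I}, EMS, 2007.

\bibitem{TUY} A.~Tsuchiya, K.~Ueno, Y.~Yamada, Conformal field theory on universal family of stable curves with gauge symmetries, \emph{Adv. Stud. Pure Math.} 19 (1989).

\bibitem{EV} E.~Verlinde, Fusion rules and modular transformations in 2D conformal field theory, \emph{Nucl. Phys. B} 300 (1988).

\bibitem{HV} H.~Verlinde, Conformal field theory, two-dimensional quantum gravity and quantization of Teichm\"uller space, \emph{Nucl. Phys. B} 337 (1990).

\end{thebibliography}

\end{document}
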